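\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\e}{\epsilon}
\newcommand{\ez}{\mathbf{e}_z}
\newcommand{\et}{\mathbf{e}_\theta}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Long-time dynamics of a vortex ring and its wake}
\author{Claude}
\date{Autonomous unpublished manuscript}

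\begin{abstract}
We study the limit $t\to\infty$ for axisymmetric Euler flows without swirl whose relative vorticity is nonnegative and bounded, with finite circulation and impulse. No smallness, concentration, or closeness to a steady ring is assumed. Along suitable sequences of times, the velocity splits into finitely or countably many coherent vortices, up to an error that vanishes in the energy norm. A coherent vortex is an eternal solution whose vorticity is compact modulo translations.

The main result is that vorticity left behind can never mix away completely: the asymptotic speed of the rear end of the support is the infimum of the speeds of the coherent vortices. Hence the tail shed by a thin ring always produces a secondary coherent vortex, which decides the alternative between mixing and re-organization posed by Guo, Jeong, and Zhao. Every nonzero real-analytic datum emits infinitely many coherent vortices, with speeds tending to zero. Near Hill's vortex and other energy maximizers, the secondary structure is present at all large times.
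\end{abstract}

\maketitle

\section{Introduction}

A vortex ring in an ideal fluid propels itself along its axis and leaves behind whatever vorticity cannot keep up. For thin rings, Guo, Jeong, and Zhao \cite{GJZ} established both effects for all time. The core follows the Kelvin--Hicks law, and vorticity placed too far from the core is drawn into a tail whose length grows linearly. They asked what finally becomes of this tail \cite[Section 4, Problem 3]{GJZ}. It may mix, converging weak-$*$ to a diffuse background, or its own induction may gather it into smaller coherent vortices.

Mixing looks plausible, because a filament of fixed volume loses its energy when it is stretched uniformly. We prove that complete mixing is impossible. This holds for every flow with one-signed vorticity in the natural class, whether or not it resembles a thin ring. The results are as follows.

\begin{enumerate}
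\item \textbf{Resolution into coherent vortices.} Along suitable sequences of times, all the energy is carried by eternal solutions that remain compact up to translation. All of them move forward.
\item \textbf{A nonempty wake contains a coherent vortex.} If the solution emits no coherent vortex slower than $c$, then for every $c'<c$ the region $\{z<c't\}$ eventually contains no vorticity at all.
\item \textbf{Infinite cascade.} Either the entire support travels at a positive speed, or the solution emits infinitely many coherent vortices of smaller and smaller speed and energy. The second case occurs whenever the initial vorticity has full support, for instance for a Gaussian.
\end{enumerate}

\subsection{Axisymmetric Euler equation}

Let $(r,\theta,z)$ be the cylindrical coordinates of $X\in\R^3$. An axisymmetric flow without swirl has velocity $u=u_r\mathbf{e}_r+u_z\ez$ and vorticity $\Omega=w\,\et$. In terms of the relative vorticity $\xi=w/r$, the Euler equations become
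\begin{equation}\label{eq:euler}
\partial_t\xi+\nabla\cdot(u\,\xi)=0,\qquad u=u[\xi]:=\nabla\times(-\Delta)^{-1}(r\xi\,\et).
\end{equation}
Up to constant factors, the circulation, impulse, and energy are
\[
M(\xi)=\int\xi\,dX,\qquad P(\xi)=\int r^2\xi\,dX,\qquad E(\xi)=\int|u[\xi]|^2\,dX .
\]
These are $2\pi$ times the quantities $M_0$, $M_2$, $E$ of \cite{GJZ}. For $K>0$ set
\[
\cA_K=\{\xi\ \text{axisymmetric}:\ 0\le\xi\le K,\ M(\xi)+P(\xi)\le K\},
\]
with the weak-$*$ topology of $L^\infty$. A \emph{solution} is a continuous map $\xi:\R\to\cA_K$, for some $K$, that satisfies \eqref{eq:euler} in distributions. Each element of $\cA_K$ is the initial value of a solution, which is unique if the initial $w$ is bounded \cite{UY,Da}. We never use uniqueness. Solutions are transported by a flow of homeomorphisms and conserve $M$, $P$, $E$ (Section \ref{sec:prelim}).

A nonzero solution $\xi^*$ is a \emph{coherent vortex} if, for every sequence $\sigma_l\in\R$, suitable translates of $\xi^*(\sigma_l)$ along the axis have a subsequence that converges strongly in $L^1(\R^3)$. Such a solution does not split, spread, or mix in either time direction. Steady rings are examples.

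A solution $\xi$ \emph{emits} the coherent vortex $\xi^*$ \emph{at speed} $c$ if there are $t_n\to\infty$ and $z_n\in\R$ such that
\begin{equation}\label{eq:emit}
\frac{z_n}{t_n}\to c,\qquad \xi(t_n+t,\cdot+z_n\ez)\overset{*}{\rightharpoonup}\xi^*(t)\quad\text{locally uniformly in }t\in\R .
\end{equation}
Thus $c$ is a mean speed, measured from time zero. We write $\cS$ for the closure of the set of all such speeds. The rear end of the vorticity is
\[
z_-(t)=\inf\{z:\ X\in\supp\xi(t)\}\in[-\infty,\infty).
\]

\subsection{Main Results}

A \emph{resolution} of $\xi$ consists of times $t_n\to\infty$ and a finite or countable family of coherent vortices $\xi^j$, with centers $z_n^j$ and speeds $c_j$, having three properties. Each $\xi^j$ satisfies \eqref{eq:emit} with $z_n=z_n^j$ and $c=c_j$. The centers separate, $|z_n^j-z_n^k|\to\infty$ for $j\neq k$. Finally, with $u^j=u[\xi^j(0)]$,
\begin{equation}\label{eq:res}
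\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|u(t_n)-\sum_{j\le J}u^j(\cdot-z_n^j\ez)\Big\|_{L^2}=0,\qquad \sum_jE(\xi^j)=E(\xi).
\end{equation}

\begin{theorem}\label{thm:res}
Let $\xi$ be a nonzero solution, and let $t_n\ge\ell_n\to\infty$. Then $\xi$ has a resolution along some sequence of times of the form $t_{n_k}+o(\ell_{n_k})$. Every resolution satisfies
\begin{equation}\label{eq:speed}
\sum_{j:\,c_j\le c}E(\xi^j)\le 2P(\xi)\max\{c,0\}\qquad\text{for all }c\in\R .
\end{equation}
More generally, every emitted coherent vortex $\xi^*$ has speed $c\ge E(\xi^*)/(2P(\xi))>0$.
\end{theorem}

This theorem accounts for the energy only. It would still allow part of the vorticity to stay behind as a cloud of vanishing energy. Our main theorem shows that such a cloud is never alone.

\begin{theorem}\label{thm:main}
Let $\xi$ be a nonzero solution. Then $\cS$ is a nonempty compact subset of $[0,\infty)$, and the following hold.
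\begin{enumerate}[\textup{(\alph*)}]
\item The rear end of the support moves with the slowest coherent vortices:
\[
\min\cS=\max\Big\{0,\ \liminf_{t\to\infty}\frac{z_-(t)}{t}\Big\}.
\]
\item If $Z(t)$ is the height of a particle starting in $\supp\xi(0)$, then $\dist(Z(t)/t,\cS)\to0$.
\item If $c>0$ and $c\notin\cS$, then the energy of the wake has a limit,
\[
\cE(c)=\lim_{t\to\infty}\int_{z<ct}|u(t)|^2\,dX .
\]
Either $\xi(t)=0$ on $\{z<ct\}$ for all large $t$, or $\cE(c)>0$. In the second case every resolution contains a vortex with $c_j<c$, and there are $m,R>0$ and $\zeta_1(t)<ct$ such that
\begin{equation}\label{eq:lump}
\int_{|X-\zeta_1(t)\ez|<R}\xi(t)\,dX\ge m\qquad\text{for all large }t.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
We comment on the meaning and the limits of these statements.
\begin{itemize}
\item (\emph{Mixing}) In a fixed frame every solution tends weak-$*$ to zero, by Proposition \ref{prop:forward} below. The mixing question must therefore be posed uniformly in translations. Say that the wake behind speed $c>0$ mixes if $\xi(t_n,\cdot+z_n\ez)\overset{*}{\rightharpoonup}0$ whenever $t_n\to\infty$ and $\limsup z_n/t_n<c$. By (a), this forces $z_-(t)\ge(c-o(1))t$. So a wake mixes only if it is empty.
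\item (\emph{Frequency of resolution times}) The sequence $\ell_n$ may diverge arbitrarily slowly. Hence, for any given accuracy, the large times at which $u$ is close in $L^2$ to a finite sum of distant coherent vortices have bounded gaps.
\item (\emph{Unsteady vortices}) Coherent vortices cannot be replaced by steady rings in Theorem \ref{thm:res}. The time-periodic leapfrogging rings of \cite{GHH} are coherent and not steady.
\item (\emph{What is not proved}) We do not show that the vortices capture all of the circulation, nor that their speeds converge. In general, a slow vortex is found along a sequence of times. Presence at all large times is proved behind any speed $c\notin\cS$, and Theorem \ref{thm:max} supplies such a speed from conserved quantities alone.
\end{itemize}
\end{remark}

Every emitted vortex has positive speed. If the rear end does not, then no vortex can be the slowest one.

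\begin{theorem}\label{thm:cascade}
For a nonzero solution $\xi$, exactly one of the following holds.
\begin{enumerate}[\textup{(\Roman*)}]
\item There is $c>0$ such that $\supp\xi(t)\subset\{z\ge ct\}$ for all large $t$.
\item The solution emits infinitely many coherent vortices $\xi^k$, at speeds $c_k\downarrow0$, with energies $0<E(\xi^k)\le2P(\xi)c_k$.
\end{enumerate}
Case \textup{(II)} holds whenever $\supp\xi(0)\cap\{z\le L\}$ is unbounded for some $L$. In particular it holds for every nonzero real-analytic datum in $\cA_K$.

In case \textup{(II)}, every resolution contains infinitely many vortices simultaneously, unless $\cS$ contains an interval $[0,c_0]$ with $c_0>0$. This exception cannot occur if the distribution of the energy in the variable $z/t$ has a limit as $t\to\infty$.
\end{theorem}

We now return to the thin rings of \cite{GJZ}, normalized to unit radius and circulation. Their core travels at speed $V_\e+O(1)$, where $V_\e=\frac1{4\pi}|\log\e|$.

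\begin{corollary}\label{cor:thin}
Given $c_1>0$, there are $c_d,\e_0>0$ with the following property. Let $0<\e\le\e_0$, and let $\xi_0=w_0/r$ be compactly supported, with
\[
0\le\xi_0<\frac{c_1}{\e^2},\qquad \Big|\frac{M(\xi_0)}{2\pi}-1\Big|+\Big|\frac{P(\xi_0)}{2\pi}-1\Big|<\frac{c_1}{|\log\e|},\qquad \big|E(\xi_0)-|\log\e|\big|<c_1 .
\]
Suppose that the filamentation criterion of \cite{GJZ} holds: there is a nonzero $w_d$ with $0\le w_d\le w_0$ and $\|w_d/r\|_{L^\infty}\le c_d^{-1}|\log\e|^2\int w_d\,dr\,dz$. Then the solution emits a secondary coherent vortex at a speed in $(0,V_\e/2)$.
\end{corollary}

Near an energy maximizer, the secondary structure never disappears. For $1<p\le\infty$, let
\[
I_p=\sup\{E(\xi):\ \xi\ge0,\ P(\xi)\le1,\ \|\xi\|_{L^p}\le1\}.
\]
This number is finite and is attained by steady rings. The maximizer is Hill's vortex for $p=\infty$, and the maximizers are thin toroidal rings for $p$ close to $1$ \cite{Bu,AW}. We locate the main ring by the \emph{median} $\zeta(t)$, the least height such that $\{z\le\zeta(t)\}$ contains half of the energy.

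\begin{theorem}\label{thm:max}
Given $1<p\le\infty$ and $K>0$, there is $\delta>0$ such that the following holds for every solution with values in $\cA_K$ satisfying
\[
P(\xi)\le1,\qquad\|\xi\|_{L^p}\le1,\qquad E(\xi)\ge(1-\delta)I_p .
\]
We have $\liminf_{t\to\infty}\zeta(t)/t\ge I_p/4$, the speed $c_*=I_p/8$ is not in $\cS$, and exactly one of two cases occurs.
\begin{enumerate}[\textup{(\alph*)}]
\item There is no tail of linear length: $z_-(t)=\zeta(t)+o(t)$.
\item The energy in $\{z<c_*t\}$ converges to a positive limit. Every resolution contains a secondary coherent vortex slower than $c_*$, and \eqref{eq:lump} holds with $c=c_*$.
\end{enumerate}
\end{theorem}

\subsection{Ideas of the proof}

The argument has two parts.

\smallskip\noindent\textbf{Energy moves forward in lumps.}
The inequality $E\le CP^{7/5}$ is superlinear. It forces the energy, viewed on the scale $z\sim t$, to sit on the atoms of the impulse. For one-signed vorticity, the flux of impulse is at least half the energy. An atom must move with the impulse it contains, and this gives \eqref{eq:speed}. To make all the lumps coherent, we minimize $\sum_j\|\xi^j\|_{L^2}^4$ over the possible limits. Any further splitting or mixing would lower this quantity.

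\smallskip\noindent\textbf{A wake cannot lose its last energy.}
Here we compare two rates.

\smallskip\noindent\underline{1. Stretching is slow.}
Since $\xi$ is bounded, vorticity of mass $m$ in a slab of length $t$ has energy at least of order $m^3t^{-2}$. The cheapest arrangement is a thin filament along the axis.

\smallskip\noindent\underline{2. Leakage is smaller still.}
Suppose that no vortex travels at speeds near $c$. Then the plane $z=ct$ outruns the fluid around it, and energy can pass forward through it only by the nonlocal action of the pressure. We show that the total loss after time $t$ is $o(t^{-2})$.

\smallskip
A wake whose energy tends to zero therefore has energy $o(t^{-2})$, and so it has no mass. The two exponents coincide, which makes the gain from $O(t^{-2})$ to $o(t^{-2})$ essential.

\subsection{Literature on vortex rings}

\subsubsection{Steady rings and their stability}
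Steady rings were constructed variationally in \cite{FB,FT,Bu}, and orbital stability within the axisymmetric class is proved in \cite{Ch,CQZZ,AW}. Concentration of a general thin ring for all time goes back to \cite{BCM}, and its position was determined in \cite{GJZ}. Orbital stability of ordered trains of dipoles in the half-plane is proved in \cite{AJY}. These results control the main vortices and treat the shed vorticity as a small error.

\subsubsection{Filamentation}
The tail behind a perturbed Hill's vortex was predicted in \cite{MoMo} and established in \cite{CJ}. For thin rings see \cite{GJZ}, and for the half-plane see \cite{ISG,CS}. These works measure the length of the tail but do not describe its fate.

\subsubsection{Large-time asymptotics for general data}
The closest earlier result is due to Iftimie, Lopes Filho, and Nussenzveig Lopes \cite{ILN}, for nonnegative vorticity in the half-plane. They assume that the vorticity, rescaled by $t$, has a limit, and they show that the limit consists of point masses whose speeds can accumulate only at zero. Their theorem allows a mass at speed zero with no slow vortices nearby. In the axisymmetric setting, Theorem \ref{thm:main} excludes this, without assuming convergence.

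\subsubsection{Origin of the methods}
Almost monotonicity of a conserved density behind a moving front comes from the work of Martel and Merle on the generalized KdV equation \cite{MM}. We use the concentration-compactness method of Lions \cite{Li}. Decompositions into solutions that are compact modulo symmetries appear for dispersive equations in \cite{Tao,DKM}. Minimizing a convex Casimir over weak limits is an idea of Shnirelman \cite{Sh}, which \v{S}ver\'ak \cite{Sv} used to find compact orbits in two-dimensional bounded domains; see also \cite{DD}. The identity for the axial moment of the impulse is classical \cite{Lamb}, and a weighted form of it is central in \cite{GJZ}.

\subsubsection{Contribution of the present work}
The main new step is the comparison of the two rates above, which turns an almost monotonicity formula into a proof that a new vortex exists. Together with \eqref{eq:speed}, it gives a description of arbitrary one-signed flows, with no assumption on their behavior at large times.

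\subsection{Notation}
\begin{itemize}
\item Integrals and norms are over $\R^3$ unless indicated otherwise, and $\|\cdot\|_q$ is the $L^q$ norm. A condition on $z$ or $r$ denotes the corresponding subset of $\R^3$.
\item Constants $C$ depend on $K$ and on fixed cutoff functions, but not on time.
\item We write $\tau_\zeta f=f(\cdot+\zeta\ez)$. When the solution is fixed, $E$ and $P$ denote its energy and impulse.
\end{itemize}

\subsection{Organization of the paper}
Section \ref{sec:res} proves Theorem \ref{thm:res}. Section \ref{sec:wake} proves Theorem \ref{thm:main} and derives the remaining results from it. Section \ref{sec:open} lists open problems. Two lemmas on the velocity and the pressure are proved in the appendix.

\section{Concentration and resolution}\label{sec:res}

\subsection{Preliminaries}\label{sec:prelim}

\begin{lemma}\label{lem:static}
The following hold uniformly for $\xi\in\cA_K$ and $u=u[\xi]$.
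\begin{enumerate}[\textup{(\roman*)}]
\item $\|u\|_{6/5}+\|u\|_\infty+\|\nabla u\|_2\le C$. The fields $u$ are uniformly equicontinuous on $\R^3$ and locally log-Lipschitz.
\item There is a nondecreasing function $\varpi$, with $\varpi(0+)=0$, such that $|u(X)|\le\varpi\big(\int_{B_1(X)}|u|^2\big)$. Moreover, $\|u\|_{L^\infty(r\ge R)}$, $\|u\|_{L^2(r\ge R)}$, and $E(\xi\one_{r\ge R})$ tend to zero as $R\to\infty$.
\item $E(\xi)\le CP(\xi)^{7/5}$, and $\int(2u_z^2-u_r^2)\,dX\ge\frac12E(\xi)$.
\item If $\eta=\eta(z)$ is Lipschitz and $0\le\eta\le1$, then $\|\eta u-u[\eta\xi]\|_2\le C\|\eta'\|_\infty$.
\end{enumerate}
\end{lemma}

We often use the elementary inequality
\begin{equation}\label{eq:interp}
\|f\|_2^2\le\|f\|_\infty^{4/5}\|f\|_{6/5}^{6/5}.
\end{equation}

Let $\xi$ be a solution. By (i), $u$ generates a flow of volume-preserving homeomorphisms. This flow transports $\xi$, by uniqueness for the linear transport equation \cite{DL}. Hence the functions $\xi(t)$ are equimeasurable. The impulse is conserved, because $\frac{d}{dt}r^2=2ru_r$ along trajectories and
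\[
\int ru_r\xi\,dX=\ez\cdot\int u\times\Omega\,dX=\ez\cdot\int\Big(\tfrac12\nabla|u|^2-u\cdot\nabla u\Big)dX=0 .
\]
The field $\Omega=r\xi\et$ solves the vorticity equation, and $u\cdot\nabla u\in L^\infty_tL^2$. It follows that
\[
\partial_tu+u\cdot\nabla u+\nabla\Pi=0\quad\text{in }L^\infty_tL^2,\qquad \Pi=(-\Delta)^{-1}\partial_i\partial_j(u_iu_j),\qquad\|\Pi\|_2\le C.
\]
For bounded Lipschitz $g=g(z,t)$ we therefore have the local energy identity
\begin{equation}\label{eq:energy}
\frac{d}{dt}\int g|u|^2\,dX=\int\big(\partial_tg\,|u|^2+\partial_zg\;Q\big)\,dX,\qquad Q:=(|u|^2+2\Pi)u_z,\qquad \|Q\|_1\le C.
\end{equation}
In particular, the energy is conserved. Also, if $g'\in C_c^\infty(\R)$, then
\begin{equation}\label{eq:loglip}
\int g(z/t)|u(t)|^2\,dX\quad\text{is a Lipschitz function of }\log t .
\end{equation}

The set $\cA_K$ is compact and metrizable. By (i), the map $\xi\mapsto u[\xi]$ is continuous from $\cA_K$ into $C_{\rm loc}(\R^3)$. Equation \eqref{eq:euler} gives equicontinuity in time. So the set $\cX_K$ of solutions with values in $\cA_K$ is compact for locally uniform convergence in time.

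The next lemma localizes the energy flux.

\begin{lemma}\label{lem:flux}
Let $\xi\in\cA_K$, and let $\eta=\eta(z)$ be bounded, Lipschitz, and supported in an interval $I$. For $L>0$, let $I_L$ be the $L$-neighborhood of $I$. Then
\[
\Big|\int\eta^2Q\,dX\Big|\le3\|u\|_{L^\infty(z\in I)}\|\eta u\|_2^2+C\cR\|\eta u\|_2,\qquad \cR:=\|\eta'\|_\infty\|u\|_{L^{12/5}(z\in I_L)}^2+\|\eta\|_\infty L^{-3/2}.
\]
\end{lemma}

\subsection{Forward motion of the energy}

Fix a nonzero solution, and put $\bar c=3\sup_t\|u(t)\|_\infty$. Fix a smooth $\chi$ with $\one_{[0,1]}\le\chi\le\one_{[0,2]}$ on $[0,\infty)$. Given $T_n\to\infty$ and $s\ge0$, define measures on $\R$ by
\[
\int g\,d\mu_s^n=\int g\Big(\frac z{T_n}\Big)|u(T_ns)|^2\,dX,\qquad \int g\,d\pi_s^n=\int g\Big(\frac z{T_n}\Big)\chi\Big(\frac r{T_n}\Big)r^2\xi(T_ns)\,dX .
\]

\begin{lemma}\label{lem:macro}
Along a subsequence, $\mu^n_s\to\mu_s$ narrowly and $\pi_s^n\to\pi_s$ vaguely, locally uniformly in $s\ge0$. The limits have the following properties.
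\begin{enumerate}[\textup{(\roman*)}]
\item $\mu_s(\R)=E$ and $\pi_s(\R)\le P$. The measure $\mu_s$ is carried by the atoms of $\pi_s$.
\item For $0<\alpha<E$, the quantile $\zeta_\alpha(s)=\inf\{y:\mu_s((-\infty,y])\ge\alpha\}$ is $\bar c$-Lipschitz in $s$, and $\zeta_\alpha(0)=0$.
\item For each $\alpha$, and for almost every $s$ such that $\zeta_\alpha(s)$ is an atom of $\mu_s$,
\[
\dot\zeta_\alpha(s)\ge\frac{\mu_s(\{\zeta_\alpha(s)\})}{2\,\pi_s(\{\zeta_\alpha(s)\})}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Compactness.} Let $g\in C_c^\infty(\R)$ and $T=T_n$. Test the Euler equation against the divergence-free field $Y=\nabla\times\big(g(z/T)\chi(r/T)\,r\et\big)$. Then $\int u\cdot Y\,dX=\int g\,d\pi^n_s$, and direct differentiation gives
\[
T\,u\otimes u:\nabla Y=g'(z/T)(2u_z^2-u_r^2)+O\big(\min\{r/T,1\}|u|^2\big).
\]
By Lemma \ref{lem:static}(ii), uniformly in $s$,
\begin{equation}\label{eq:virial}
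\frac d{ds}\int g\,d\pi_s^n=\int g'(z/T_n)(2u_z^2-u_r^2)\,dX+o(1).
\end{equation}
Together with \eqref{eq:energy}, this gives equicontinuity in $s$, and hence vague limits $\mu_s$ and $\pi_s$ along a subsequence.

Now let $G'=\eta^2$ with $\eta\in C_c^\infty(\R)$. Apply \eqref{eq:energy} to $G((z\mp\bar ct)/T_n)$, and use Lemma \ref{lem:flux} with $L=T_n$. We find
\[
\frac d{ds}\int G(y-\bar cs)\,d\mu^n_s\le\frac C{T_n},\qquad \frac d{ds}\int G(y+\bar cs)\,d\mu^n_s\ge-\frac C{T_n}.
\]
Since $\mu_0^n\to E\delta_0$, no energy escapes to infinity, so the convergence is narrow. Letting $G$ approach a step function gives (ii).

\smallskip\noindent\textbf{Atoms.} Let $\eta\in C_c^\infty(\R)$ with $0\le\eta\le1$, and put $\eta_n=\eta(z/T_n)$. By Lemma \ref{lem:static}(ii)--(iv),
\[
\|\eta_nu\|_2\le\|u[\eta_n\chi(r/T_n)\xi]\|_2+o(1)\le C\Big(\int\eta\,d\pi^n_s\Big)^{7/10}+o(1).
\]
Thus $\mu_s(I)\le C\pi_s(I)^{7/5}$ for all compact intervals $I$, and by exhaustion for all intervals. Remove the finitely many atoms of $\pi_s$ of mass greater than $\e$. What remains is a finite disjoint union of intervals of $\pi_s$-mass at most $2\e$, so its $\mu_s$-mass is at most $C\e^{2/5}P$. This proves (i).

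\smallskip\noindent\textbf{Speed of an atom.} The flux density $2u_z^2-u_r^2$ in \eqref{eq:virial} is bounded in absolute value by $2|u|^2$. Along a further subsequence, the flux therefore converges in space-time to a measure $v(s,y)\,d\mu_s(y)\,ds$ with $|v|\le2$, and
\begin{equation}\label{eq:cont}
\partial_s\pi+\partial_y(v\mu)=0.
\end{equation}
Lemma \ref{lem:static}(iv), followed by (iii) applied to $\eta_n\xi$, gives
\[
\int\eta_n^2(2u_z^2-u_r^2)\,dX\ge\frac12\int\eta_n^2|u|^2\,dX-o(1).
\]
So we may take $v\ge\frac12$.

Choose $h\in C_c^\infty(\R)$ with $h'(0)=1$, and let $\phi\in C_c^\infty(0,\infty)$. Test \eqref{eq:cont} against $\phi(s)\,\e\,h\big((y-\zeta_\alpha(s))/\e\big)$. This is legitimate, as one sees by first mollifying the Lipschitz function $\zeta_\alpha$. As $\e\to0$, the factor $h'((y-\zeta_\alpha)/\e)$ converges boundedly to the indicator of $\{y=\zeta_\alpha\}$, and the term containing $\phi'$ vanishes. Hence, for almost every $s$,
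\[
\dot\zeta_\alpha(s)\,\pi_s(\{\zeta_\alpha(s)\})=v(s,\zeta_\alpha(s))\,\mu_s(\{\zeta_\alpha(s)\}).
\]
This gives (iii).
\end{proof}

\begin{proposition}\label{prop:forward}
For every $c\in\R$,
\[
\limsup_{t\to\infty}\int_{z\le ct}|u(t)|^2\,dX\le2P\max\{c,0\}.
\]
For $c>\bar c$, the energy in $\{z\ge ct\}$ tends to zero.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:macro} to an arbitrary sequence $T_n\to\infty$. The second claim follows from (ii). For the first, put $e=\mu_1((-\infty,c])$ and suppose that $e>0$.

Fix $s$. For each atom $a$ of $\mu_s$, let $e_a$ be the Lebesgue measure of $\{\alpha\in(0,e):\zeta_\alpha(s)=a\}$. Then $e_a\le\mu_s(\{a\})$, and $\sum_ae_a=e$ by (i). By (iii), Fubini's theorem, and the Cauchy--Schwarz inequality, for almost every $s$,
\[
\int_0^e\dot\zeta_\alpha(s)\,d\alpha\ge\sum_a\frac{e_a^2}{2\pi_s(\{a\})}\ge\frac{e^2}{2P}.
\]
Integrate over $0<s<1$, and use $\zeta_\alpha(1)\le c$ for $\alpha<e$. This gives $ce\ge e^2/(2P)$, as required.
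\end{proof}

\subsection{Coherent vortices}

A \emph{decomposition} of a sequence $\xi_n\in\cX_K$ is a finite or countable family of nonzero $\xi^j\in\cX_K$, with centers $z_n^j$, such that
\[
|z_n^j-z_n^k|\to\infty\ \ (j\ne k),\qquad\tau_{z_n^j}\xi_n\to\xi^j\ \text{in }\cX_K,\qquad\sum_jE(\xi^j)=\lim_nE(\xi_n).
\]
The first two conditions alone imply, by lower semicontinuity on disjoint slabs, that
\begin{equation}\label{eq:add}
\sum_jH(\xi^j)\le\liminf_nH(\xi_n)\qquad\text{for }H=E,\ H=P,\ \text{and }H=\|\cdot\|_q^q\ \ (1\le q<\infty).
\end{equation}

\begin{lemma}\label{lem:dec}
Every sequence in $\cX_K$ has a subsequence with a decomposition. Let $f[\xi]$ denote either $u[\xi]$ or $\varrho*\xi$, where $\varrho$ is a radial mollifier. For every decomposition and every $t\in\R$,
\begin{equation}\label{eq:dec}
\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|f[\xi_n(t)]-\sum_{j\le J}\tau_{-z_n^j}f[\xi^j(t)]\Big\|_2=0 .
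\end{equation}
\end{lemma}

\begin{proof}
In both cases the functions $f[\xi]$, $\xi\in\cA_K$, are bounded in $L^{6/5}\cap L^\infty$ and tend to zero uniformly as $r\to\infty$. They depend continuously on $\xi$ in $C_{\rm loc}$. Suppose that separated centers and limits are given for $j\le J$, and put
\[
\delta_J=\lim_{R\to\infty}\limsup_{n\to\infty}\ \sup\big\{|f[\xi_n(t)](X)|:\ |z-z_n^j|\ge R\text{ for all }j\le J\big\}.
\]
In each slab $|z-z_n^j|<R$, the convergence to $\tau_{-z_n^j}f[\xi^j(t)]$ is strong in $L^2$. Outside these slabs we use \eqref{eq:interp}. So the $\limsup$ in \eqref{eq:dec} is at most $C\delta_J^{2/5}$.

If $\delta_J>0$, then along a subsequence there are points where $|f[\xi_n(t)]|\ge\delta_J/2$, with heights that diverge from all the previous centers. Their radii are bounded. Using these heights as new centers, we obtain a limit $\xi^{J+1}$ with $\|f[\xi^{J+1}(t)]\|_\infty\ge\delta_J/2$.

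To construct a decomposition, iterate this with $f=u$ and $t=0$, and take a diagonal subsequence. By \eqref{eq:add} and Lemma \ref{lem:static}(ii), either the process stops with $\delta_J=0$, or $\delta_J\to0$. This proves \eqref{eq:dec} in that case, and with it the identity for the energies.

Now take any decomposition, any $f$, and any $t$. If $\inf_J\delta_J>0$, a diagonal choice of points yields one more nonzero limit, separated from all the $\xi^j$. It has positive energy, which contradicts \eqref{eq:add} and the identity for the energies. Thus \eqref{eq:dec} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
For $R\in\mathbb N$, let $\varrho_R$ be a nonnegative radial mollifier at scale $1/R$, and define
\[
\Theta_R(\xi)=\iint_{|z-z'|\le R}(\varrho_R*\xi)(X)^2\,(\varrho_R*\xi)(X')^2\,dX\,dX'.
\]
Then $\Theta_R(\xi)\le\|\xi\|_2^4$, and $\Theta_R(\xi)\to\|\xi\|_2^4$ as $R\to\infty$. As a function of $\varrho_R*\xi$, it is Lipschitz on bounded subsets of $L^2$, and it is additive on functions whose supports are more than $R$ apart in $z$. By Lemma \ref{lem:dec} and \eqref{eq:add}, every decomposition therefore satisfies
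\begin{equation}\label{eq:Theta}
\lim_n\Theta_R(\xi_n(t))=\sum_j\Theta_R(\xi^j(t)),\qquad\sup_R\lim_n\Theta_R(\xi_n(0))=\sum_j\|\xi^j\|_2^4 .
\end{equation}

\smallskip\noindent\textbf{Choice of the times.} Call $\mathbf s=(s_k)$ admissible if $s_k=t_{n_k}+o(\ell_{n_k})$ for some increasing sequence $n_k$. Put
\[
\Theta(\mathbf s)=\sup_R\limsup_k\Theta_R(\xi(s_k)),\qquad\Theta_*=\inf\{\Theta(\mathbf s):\mathbf s\text{ admissible}\}.
\]
The infimum is attained. Indeed, take $\mathbf s^l$ with $\Theta(\mathbf s^l)\le\Theta_*+1/l$. Choose a term $s_l$ of $\mathbf s^l$ so far out that $\Theta_R(\xi(s_l))\le\Theta_*+2/l$ for all $R\le l$, and that the sequence $(s_l)$ is admissible. Subsequences of a minimizer are again minimizers. So we may fix a minimizer for which $\xi(s_k+\cdot)$ has a decomposition $\{\xi^j\}$. Then $\Theta_*=\sum_j\|\xi^j\|_2^4$.

\smallskip\noindent\textbf{Coherence.} Fix $j$ and a sequence $\sigma_l\in\R$. After passing to a subsequence, $\xi^j(\sigma_l+\cdot)$ has a decomposition $\{\hat\xi^i\}$. By \eqref{eq:Theta}, we can choose $k_l$ so large that $s_l'=s_{k_l}+\sigma_l$ is admissible and
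\[
\Theta_R(\xi(s_l'))\le\sum_{j'}\Theta_R(\xi^{j'}(\sigma_l))+\frac1l\qquad\text{for all }R\le l.
\]
Using \eqref{eq:Theta} again, and conservation of the $L^2$ norms, we get
\[
\Theta_*\le\Theta(\mathbf s')\le\sum_i\|\hat\xi^i\|_2^4+\sum_{j'\ne j}\|\xi^{j'}\|_2^4 .
\]
Together with \eqref{eq:add}, this yields
\[
\|\xi^j\|_2^4\le\sum_i\|\hat\xi^i\|_2^4\le\Big(\sum_i\|\hat\xi^i\|_2^2\Big)^2\le\|\xi^j\|_2^4 .
\]
Hence there is exactly one profile $\hat\xi$, and it has the same $L^2$ norm as $\xi^j$. The corresponding translates of $\xi^j(\sigma_l)$ therefore converge strongly in $L^2$. They are equimeasurable, so their limit has the same distribution function and the same integral. Thus they converge in $L^1$, and $\xi^j$ is coherent.

\smallskip\noindent\textbf{Speeds.} By Proposition \ref{prop:forward}, each sequence $z_k^j/s_k$ is bounded, so we may assume that it converges. With \eqref{eq:dec}, this gives a resolution. In any resolution, the sum of the energies of the vortices with $c_j\le c$ is at most $\liminf\int_{z\le c't_n}|u(t_n)|^2\,dX$ for every $c'>c$. Proposition \ref{prop:forward} gives \eqref{eq:speed}. The same argument applies to a single emitted vortex.
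\end{proof}

It follows that $\cS$ is a nonempty compact subset of $[0,\bar c]$. We record how it governs the energy. Given any $t_n\to\infty$, apply Theorem \ref{thm:res} with $\ell_n=t_n$. By \eqref{eq:res} and \eqref{eq:loglip}, along a subsequence of the original times,
\begin{equation}\label{eq:dist}
\int g(z/t_n)|u(t_n)|^2\,dX\to\sum_jg(c_j)E(\xi^j)\qquad\text{whenever }g'\in C_c^\infty(\R).
\end{equation}
Combining this with Lemma \ref{lem:static}(ii), we obtain
\begin{equation}\label{eq:quiet}
\|u(t)\|_{L^2(z/t\in I)}+\|u(t)\|_{L^\infty(z/t\in I)}\to0\qquad\text{for every closed interval $I$ disjoint from }\cS .
\end{equation}
Here $I$ may be unbounded. Conversely, if the energy in $\{at<z<bt\}$ tends to zero, then $(a,b)\cap\cS=\emptyset$.

\section{The wake and the cascade}\label{sec:wake}

\subsection{Two bounds on the energy of the wake}

\begin{lemma}\label{lem:lower}
For $\xi\in\cA_K$ and $L\ge1$,
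\[
\Big(\int_{|z|\le L}\xi\,dX\Big)^3\le CL^2\int_{|z|\le2L}|u|^2\,dX .
\]
\end{lemma}

\begin{proof}
Let $m=\int_{|z|\le L}\xi\,dX$, and assume $m>0$. Put $\rho^2=m/(8\pi KL)$ and $R^2=4K/m$, so that $\rho<1<R$. The part of the slab with $r\le\rho$ carries mass at most $m/4$, because $\xi\le K$. The region $r\ge R$ carries mass at most $m/4$, because $P(\xi)\le K$.

Let $\phi(r)$ equal $\min\{r^2/\rho^2,1\}$ for $r\le R$, decrease linearly to zero on $[R,2R]$, and vanish afterwards. Put $B=\phi(r)\chi(|z|/L)\,r^{-1}\et$. This field is Lipschitz and compactly supported, and
\[
\frac m2\le\int\Omega\cdot B\,dX=\int u\cdot\nabla\times B\,dX .
\]
Since $R/\rho\le CL^{1/2}/m$,
\[
\|\nabla\times B\|_2^2\le CL\int_0^\infty\frac{\phi'^2}{r}\,dr+\frac CL\int_0^\infty\frac{\phi^2}{r}\,dr\le\frac{CL}{\rho^2}+\frac CL\Big(1+\log\frac R\rho\Big)\le\frac{CL^2}{m}.
\]
The Cauchy--Schwarz inequality finishes the proof.
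\end{proof}

\begin{proposition}\label{prop:mono}
Let $\xi$ be a nonzero solution, let $0<a<b$, and suppose that
\[
\limsup_{t\to\infty}\|u(t)\|_{L^\infty(at\le z\le bt)}<\frac a3 .
\]
Then $(a,b)\cap\cS=\emptyset$. For every $c\in(a,b)$ the limit $\cE(c)$ exists, and
\begin{equation}\label{eq:mono}
\int_{z<ct}|u(t)|^2\,dX\le\cE(c)+o(t^{-2}).
\end{equation}
\end{proposition}

\begin{proof}
Take $\eta\in C_c^\infty(a,b)$ with $\int_\R\eta^2=1$. Put $G(y)=\int_y^\infty\eta^2$, and define
\[
W(t)=\int G(z/t)|u|^2\,dX,\qquad D(t)=\int\eta(z/t)^2|u|^2\,dX.
\]
Fix $[a',b']\subset(a,b)$ with $\supp\eta\subset(a',b')$. By \eqref{eq:energy},
\[
tW'(t)=\int\eta(z/t)^2\Big(\frac zt|u|^2-Q\Big)dX .
\]
On the support of the integrand, $z/t\ge a$. Apply Lemma \ref{lem:flux}, with $L$ a small multiple of $t$. There is $\gamma>0$ such that, for large $t$,
\begin{equation}\label{eq:W}
tW'\ge2\gamma D-C\cR\sqrt D\ge\gamma D-C\cR^2,\qquad\cR(t)\le\frac Ct\|u(t)\|^2_{L^{12/5}(a't\le z\le b't)}+\frac C{t^{3/2}} .
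\end{equation}

First use only the bound $\cR=O(t^{-1})$. Since $0\le W\le E$, it shows that $W$ converges and that $\int^\infty D\,dt/t<\infty$. By \eqref{eq:loglip}, $D$ is Lipschitz in $\log t$, so $D(t)\to0$. As $\eta$ is arbitrary, the energy in $\{a't\le z\le b't\}$ tends to zero for every $[a',b']\subset(a,b)$. Hence $(a,b)\cap\cS=\emptyset$, and $\cE(c)$ exists and equals $\lim W$.

Now return to \eqref{eq:W}. Interpolating between $L^2$ and $L^\infty$, we see that the $L^{12/5}$ norm there tends to zero. Thus $\cR=o(t^{-1})$, and
\[
W(t)\le\cE(c)+C\int_t^\infty\cR(t')^2\,\frac{dt'}{t'}=\cE(c)+o(t^{-2}).
\]
Choosing $\eta$ supported in $(c,b)$ gives \eqref{eq:mono}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Part (c).} Let $c>0$ with $c\notin\cS$. Choose $0<a<c<b$ with $[a,b]\cap\cS=\emptyset$. By \eqref{eq:quiet}, Proposition \ref{prop:mono} applies, so $\cE(c)$ exists.

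Suppose that $\cE(c)=0$. Then the energy in $\{z\le bt\}$ tends to zero, so $\|u(t)\|_{L^\infty(z\le ct)}\to0$. Choose $T$ such that this norm is less than $c$ for $t\ge T$. We claim that $\xi(t_0)=0$ on $\{z<ct_0\}$ for every $t_0\ge T$.

Let $m$ be the mass of $\xi(t_0)$ in that region. Particles in the region cannot cross the moving plane $z=ct$. Their velocity therefore tends to zero, and each of them satisfies $Z(t)/t\to0$. For large $t$, a mass of at least $m/2$ then lies in $\{|z|\le ct/4\}$. Lemma \ref{lem:lower} and \eqref{eq:mono} give
\[
m^3\le Cc^2t^2\int_{z<ct}|u(t)|^2\,dX=o(1).
\]
Hence $m=0$, which proves the claim.

Suppose instead that $\cE(c)>0$. By \eqref{eq:res}, every resolution satisfies $\sum_{c_j<c}E(\xi^j)=\cE(c)$, so it contains a vortex slower than $c$. If \eqref{eq:lump} failed, there would be times $t_n\to\infty$ at which every ball $B_n(\zeta\ez)$ with $\zeta<ct_n$ carries mass at most $1/n$. Apply Lemma \ref{lem:dec} to $\xi(t_n+\cdot)$. The energy in $\{z<at_n\}$ tends to $\cE(c)>0$, so some nonzero profile has $z_n^j<ct_n$ for infinitely many $n$. This is a contradiction.

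\smallskip\noindent\textbf{Part (a).} A vortex emitted at speed $c$ provides points of $\supp\xi(t_n)$ at height $(c+o(1))t_n$. Thus $\liminf z_-(t)/t\le\min\cS$. Conversely, if $0<c<\min\cS$, then $\cE(c)=0$ by \eqref{eq:quiet}. Part (c) gives $z_-(t)\ge ct$ for all large $t$.

\smallskip\noindent\textbf{Part (b).} The function $y(t)=Z(t)/t$ is bounded for $t\ge1$ and solves $t\dot y=u_z-y$. Let $I$ be a compact interval disjoint from $\cS\cup\{0\}$. By \eqref{eq:quiet}, for large $t$ we have $|t\dot y+y|\le|y|/2$ whenever $y\in I$. So $y$ can only cross $I$ in the direction of the origin. It does so in finite time and cannot return. All limit points of $y$ therefore lie in $\cS\cup\{0\}$. If $0\notin\cS$, then part (a) excludes the limit point $0$, since the particle stays in $\supp\xi(t)$.
\end{proof}

\subsection{The cascade and thin rings}

\begin{proof}[Proof of Theorem \ref{thm:cascade}]
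By Theorem \ref{thm:main}(a), case (I) is equivalent to $\min\cS>0$. Emitted vortices have positive speeds, so $0\in\cS$ exactly when these speeds accumulate at zero. With the energy bound in Theorem \ref{thm:res}, this is case (II).

Suppose that $\supp\xi(0)\cap\{z\le L\}$ is unbounded and that (I) holds. Choose $T$ with $\supp\xi(T)\subset\{z\ge cT\}$ and $cT>L+1$. Since $u\in C([0,T];L^2)$, Lemma \ref{lem:static}(ii) shows that $u(t,X)\to0$ as $|X|\to\infty$, uniformly for $t\in[0,T]$. A sufficiently distant particle of $\supp\xi(0)\cap\{z\le L\}$ therefore moves by less than $1$ up to time $T$. This is a contradiction. A nonzero real-analytic function has full support, so the criterion applies to it.

Assume (II), and assume that $\cS$ contains no interval $[0,c_0]$. Then there are arbitrarily small $c>0$ outside $\cS$. For each of them $\cE(c)>0$, by Theorem \ref{thm:main}(c) and the failure of (I). So every resolution contains vortices of arbitrarily small positive speed, and hence infinitely many vortices.

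Finally, suppose that the distribution of the energy in $z/t$ converges to a measure $\mu$, and let $c>0$. The mass $\mu((c,c+\e))$ tends to zero with $\e$. By Lemma \ref{lem:static}(ii), if $\e$ is small, Proposition \ref{prop:mono} applies to every $[a,b]\subset(c,c+\e)$. Thus $\cS$ misses $(c,c+\e)$. As $c$ is arbitrary, $\cS$ contains no interval.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:thin}]
Transport $w_d/r$ by the flow, and let $Z_d(t)$ be the $z$-coordinate of the barycenter of $w_d(t)\,dr\,dz$. By \cite[Theorem 3.1]{GJZ}, for small $\e$,
\[
Z_d(t)\le Z_d(0)+\ell_0\big(c_d^{-1/2}|\log\e|+c_d^{-1}+1\big)t\qquad(t\ge0),
\]
where $\ell_0$ depends only on $c_1$. For $c_d$ large and $\e$ small, the coefficient of $t$ is at most $V_\e/4$. Since $z_-(t)\le Z_d(t)$, Theorem \ref{thm:main}(a) gives $\min\cS\le V_\e/4$. So some coherent vortex is emitted at a speed less than $V_\e/2$, and this speed is positive by Theorem \ref{thm:res}.
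\end{proof}

\subsection{Persistence near energy maximizers}

\begin{proof}[Proof of Theorem \ref{thm:max}]
\textbf{One dominant vortex.} By scaling,
\[
E(\xi)\le I_pP(\xi)^{\alpha}\|\xi\|_p^{\beta},\qquad\alpha=\frac{7p-6}{5p-3},\quad\beta=\frac{3p}{5p-3},
\]
with the limiting exponents for $p=\infty$. Put $\gamma=\alpha+\beta/p>1$. In any resolution, \eqref{eq:add} and H\"older's inequality give $\sum_j(E(\xi^j)/I_p)^{1/\gamma}\le1$. Therefore
\[
1-\delta\le\sum_j\frac{E(\xi^j)}{I_p}\le\Big(\max_j\frac{E(\xi^j)}{I_p}\Big)^{1-1/\gamma}.
\]
So one vortex has energy at least $(1-\delta')I_p$, and the others together have at most $\delta'I_p$, where $\delta'\to0$ as $\delta\to0$. Choose $\delta$ so small that $\delta'\le\frac14$ and $\varpi(2\delta'I_p)\le I_p/30$.

By \eqref{eq:dist}, each measure $\mu_s$ with $s>0$ in Lemma \ref{lem:macro} has an atom of mass at least $(1-\delta')I_p$. This is more than half of its total mass. The atom is thus located at $\zeta_{E/2}(s)$, and $\zeta(T_ns)/T_n\to\zeta_{E/2}(s)$ locally uniformly in $s>0$. Lemma \ref{lem:macro}(iii) gives $\dot\zeta_{E/2}\ge I_p/4$ almost everywhere. The sequence $T_n$ is arbitrary. We conclude that $\liminf\zeta(t)/t\ge I_p/4$, that $z_-(t)\le\zeta(t)+o(t)$, and that for every $\e>0$ and all large $t$,
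\begin{align}
\zeta(t')&\ge\zeta(t)+\tfrac14I_p(t'-t)-\tfrac14\e t&&\text{for }t\le t'\le2t,\label{eq:A}\\
|u(t,X)|&\le I_p/30&&\text{for }|z-\zeta(t)|\ge\e t/4.\label{eq:B}
\end{align}
Proposition \ref{prop:mono} now applies with $a=I_p/9$ and $b=I_p/7$. Hence $c_*\notin\cS$.

\smallskip\noindent\textbf{A tail reaches the wake.} Suppose that (a) fails. Then for some $\e\in(0,I_p/16)$ there are arbitrarily large times $t$ at which a particle of the support has $Z(t)\le\zeta(t)-\e t$. Fix one such $t$, large enough for \eqref{eq:A} and \eqref{eq:B} to hold from then on.

For $t'\in[t,2t]$, as long as $Z(t')\le Z(t)+\frac1{30}I_p(t'-t)+\frac14\e t$, inequality \eqref{eq:A} gives $\zeta(t')-Z(t')\ge\e t/2\ge\e t'/4$. By \eqref{eq:B} and continuity, the particle has speed at most $I_p/30$ throughout $[t,2t]$. It follows that
\[
\zeta(2t)-Z(2t)\ge\Big(\frac14-\frac1{30}\Big)I_pt\ge2\e t .
\]
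We can therefore repeat the argument on $[2t,4t]$, and so on. The particle has speed at most $I_p/30<c_*$ forever, so the support meets $\{z<c_*t\}$ at all large times. Theorem \ref{thm:main}(c) gives (b). Conversely, (b) excludes (a), by \eqref{eq:lump}.
\end{proof}

\section{Open Problems}\label{sec:open}

\noindent\textbf{Problem 1. Convergence of the speeds.}
Is $\cS$ always discrete in $(0,\infty)$? Our estimates allow vortices to change their mean speeds on longer and longer time scales, and to overtake each other infinitely often. A positive answer would remove the exception in Theorem \ref{thm:cascade}.

\medskip\noindent\textbf{Problem 2. The remainder of the cascade.}
In case (II), can a positive part of the circulation have asymptotic speed zero, or do the infinitely many vortices carry all of it? Theorem \ref{thm:main} shows that a wake keeps producing vortices, but it gives no rate at which they deplete it.

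\medskip\noindent\textbf{Problem 3. Compactly supported data.}
Which compactly supported data produce an infinite cascade? A secondary vortex travels along the tail of the primary one, and we do not know whether it can absorb that tail entirely.

\appendix
\section{}

\subsection{Proof of Lemma \ref{lem:static}}

(i) The velocity induced by a circular filament of unit radius and unit circulation is $O(1/\dist)$ near the circle and $O(|X|^{-3})$ at infinity. It therefore belongs to $L^{6/5}(\R^3)$. For radius $r$, its norm is multiplied by $r^{3/2}$. Minkowski's inequality gives $\|u\|_{6/5}\le C\int r^{3/2}\xi\,dX\le C$. Next, $\|\nabla u\|_2^2=\int r^2\xi^2\,dX\le K^2$. The $L^\infty$ bound is the inequality of Feng and \v{S}ver\'ak \cite[Section 2]{FS}:
\[
\|u\|_\infty\le C\|\xi\|_\infty^{1/2}M(\xi)^{1/4}P(\xi)^{1/4}.
\]
Since $M(\xi\one_{r\ge R})\le K/R^2$, it also gives
\begin{equation}\label{eq:outer}
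\|u[\xi\one_{r\ge R}]\|_\infty\le CR^{-1/2}.
\end{equation}
The field $u[\xi\one_{r<R}]$ has vorticity bounded in $L^1\cap L^\infty$ by a constant depending on $R$, so it is log-Lipschitz. With \eqref{eq:outer}, this proves uniform equicontinuity. The outer field is bounded and harmonic in $\{r<R\}$, which gives the local log-Lipschitz bound for $u$.

\smallskip
(ii) By equicontinuity, if $|u(X)|\ge\delta$, then $|u|\ge\delta/2$ on a ball around $X$ whose radius depends only on $\delta$. This yields $\varpi$. By axisymmetry, the same lower bound holds on a solid torus of volume at least $c(\delta)r$. As the energy is bounded, $r\le C(\delta)$. So $\|u\|_{L^\infty(r\ge R)}\to0$. The two $L^2$ statements follow from this, \eqref{eq:outer}, and \eqref{eq:interp}.

\smallskip
(iii) Write $u=\nabla\times(rf\,\et)$. As in \cite{Ni}, regard $r$ as the radius in $\R^4$. Then $-\Delta f=\xi$ in $\R^5$. Up to constant factors, $E=\int_{\R^5}f\xi$ and $P=\|\xi\|_{L^1(\R^5)}$. The Hardy--Littlewood--Sobolev inequality gives
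\[
E\le C\|\xi\|^2_{L^{10/7}(\R^5)}\le C\|\xi\|_\infty^{3/5}P^{7/5}.
\]
This bound also shows that truncations of $\xi$ converge in energy. For the second claim we may therefore assume compact support.

Let $A=(-\Delta)^{-1}\Omega$, so that $u_r^2=|\partial_zA|^2$. The Fourier multiplier $k_z^2/|k|^4$ has kernel $\frac1{8\pi}\big(|X|^{-1}-z^2|X|^{-3}\big)$, and $|k|^{-2}$ has kernel $\frac1{4\pi}|X|^{-1}$. Hence
\[
\frac12E-\int u_r^2\,dX=\frac1{8\pi}\iint\frac{(z-z')^2}{|X-X'|^3}\cos(\theta-\theta')\,w(X)w(X')\,dX\,dX' .
\]
The right side is nonnegative, because $w\ge0$ and $|X-X'|^{-3}$ is an increasing function of $\cos(\theta-\theta')$. Thus $\int(2u_z^2-u_r^2)\,dX=2E-3\int u_r^2\,dX\ge E/2$.

\smallskip
(iv) The field $\eta u-u[\eta\xi]$ belongs to $L^2$. Its divergence is $\eta'u_z$ and its curl is $\eta'\ez\times u$. By the embedding $L^{6/5}\subset\dot H^{-1}$, its $L^2$ norm is at most $C\|\eta'\|_\infty\|u\|_{6/5}$. \qed

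\subsection{Proof of Lemma \ref{lem:flux}}

Write $\Pi=\mathcal T(u\otimes u)$, where $\mathcal TF=(-\Delta)^{-1}\partial_i\partial_jF_{ij}$. The operator $\mathcal T$ has norm $1$ on $L^2$, and away from the diagonal its kernel is bounded by $C|X-X'|^{-3}$. Split $u\otimes u=F+F'$, with $F=(u\otimes u)\one_{z\in I_L}$. Then
\[
\eta\Pi=\mathcal T(\eta F)+[\eta,\mathcal T]F+\eta\,\mathcal TF'.
\]
The first term has $L^2$ norm at most $\|u\|_{L^\infty(z\in I)}\|\eta u\|_2$. The commutator has kernel bounded by $C\|\eta'\|_\infty|X-X'|^{-2}$. By the Hardy--Littlewood--Sobolev inequality, the second term is at most $C\|\eta'\|_\infty\|F\|_{6/5}$ in $L^2$. In the third term only $|X-X'|\ge L$ contributes, so Young's inequality bounds it by $C\|\eta\|_\infty L^{-3/2}\|F'\|_1$. Altogether,
\[
\|\eta\Pi\|_2\le\|u\|_{L^\infty(z\in I)}\|\eta u\|_2+C\cR .
\]
Insert this into $\big|\int\eta^2Q\,dX\big|\le\|u\|_{L^\infty(z\in I)}\|\eta u\|_2^2+2\|\eta\Pi\|_2\|\eta u\|_2$. \qed

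\end{document}
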